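\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\kk}{\mathbb{F}_2}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\ssi}{\operatorname{SS}^\infty}
\DeclareMathOperator*{\holim}{holim}

\numberwithin{equation}{section}
\newtheorem{te}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{de}{Definition}[section]
\newtheorem{re}{Remark}[section]

\begin{document}

\title{Reeb Chords in Cosphere Bundles of Highly Connected Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

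\begin{abstract}
Arnold's chord conjecture is proved for every contact form and every
closed Legendrian submanifold of Maslov class zero in the cosphere
bundle of a closed $(k-1)$-connected manifold of dimension at most
$3k-1$, where $k\ge2$. This covers all simply connected manifolds of
dimensions four and five and, by contact reduction, all complex
projective complete intersections of dimension at least two. The proof
rests on an algebraic obstruction to the absence of chords which is
valid over any closed simply connected base.
\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to prove the existence of Reeb chords in cosphere
bundles over a class of manifolds that contains all closed simply
connected manifolds of dimensions four and five. Arnold's chord
conjecture \cite{ar} predicts that a closed Legendrian submanifold of
a closed contact manifold is joined to itself by a Reeb trajectory,
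whatever the contact form. In a cosphere bundle this says that a closed
wave front must at some later time be tangent to its initial position,
with the same coorientation.

The conjecture was established by Mohnke \cite{mo} for boundaries of
subcritical Stein domains and by Hutchings and Taubes \cite{ht} in
dimension three. Ritter \cite{ri} treated exactly fillable Legendrians
when the symplectic cohomology vanishes, and Shelukhin \cite{sh} has
recently obtained a large new class of contact manifolds, including
many prequantization spaces. For cosphere bundles, Bro\'ci\'c, Cant,
and Shelukhin \cite{bcs} proved the conjecture for Legendrians
isotopic to conormal bundles. Bro\'ci\'c and Cant \cite{bc} gave
criteria coming from string topology, which apply for instance to
aspherical Legendrians over orientable rationally inessential
manifolds, and Guo and Zhou \cite{gz} settled the case of the
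three-torus. Over a base such as the K3 surface, whose loop space
homology grows exponentially, the published results that we know of
restrict the topology, the isotopy class, or the fillings of the
Legendrian.

Here the only assumption on the Legendrian $\La$ is that its Maslov
class vanishes, which is automatic if $b_1(\La)=0$. The argument has
three steps. First, if the base $Q$ is simply connected and $\La$ has
no chords, then $\La$ is the microsupport of a constructible sheaf.
Second, this sheaf produces a perfect module over the chains on the
loop space of $Q$ which has infinite dimensional homology but finite
dimensional self-extensions. Third, no such module exists if the
complement of a point in $Q$ is a suspension. The chord conjecture
follows for all contact forms and all closed Legendrians of Maslov
class zero over these bases. We do not settle the case of non-zero
Maslov class, nor that of an arbitrary simply connected base; see
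Remark \ref{limits}.

The sheaf theoretic tools are due to Guillermou, Kashiwara, and
Schapira \cite{gks}, Guillermou \cite{gu}, Kuo \cite{ku}, and Kuo and
Li \cite{kl}. Comparing a geometric object with a local system on $Q$
is a familiar method for exact Lagrangians \cite{fss,gu}. The third
step is a differential graded analogue of known cases of the
Auslander--Reiten conjecture \cite{aur,hsv}, and the use of
denominators of Poincar\'e series in such questions goes back at least
to \c{S}ega \cite{se}.

The material is arranged as follows. Section 2 fixes the conventions
and states the results that we quote. The sheaf attached to a
Legendrian without chords is constructed in Section 3 (Theorem
\ref{quant}) and the obstruction is derived from it in Section 4
(Theorem \ref{obstruction}). Section 5 contains the algebraic argument
and the main result, Theorem \ref{main}. Section 6 transfers this
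result to contact quotients, and Section 7 applies it to the K3
surface and to complete intersections.

\section{Preliminaries}

Throughout, $Q$ is a closed connected manifold of dimension $n\ge2$
and coefficients are taken in $\kk$. All categories of sheaves and of
differential graded (dg) modules are unbounded derived dg categories,
and $\Hom$ and $\End$ denote their complexes of morphisms. A complex
of vector spaces, or a dg module, is called \textit{finite} if its
total homology is finite dimensional. Linear duals are denoted by
$(\cdot)^\vee$.

\subsection{Cosphere bundles and Reeb chords}
Let $\pi:S^*Q=(T^*Q\setminus0)/\RR_+\to Q$ be the cosphere bundle and
$\alpha$ any contact form for its standard contact structure. Changing
the sign of $\alpha$ only reverses time, so we assume that it induces
the standard coorientation. We write $\psi_t$ for the Reeb flow and,
for a non-empty closed Legendrian submanifold $\La$, we put
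$\La_t=\psi_t(\La)$. A \textit{chord} of $\La$ is a Reeb trajectory of
positive duration with both ends on $\La$. If there is none, we call
$\La$ \textit{chordless}. This is equivalent to
\begin{equation}\label{disjoint}
\La_s\cap\La_t=\varnothing\quad\text{for all real } s\ne t.
\end{equation}
The \textit{Maslov class} of $\La$ is the element of $H^1(\La;\ZZ)$
given by the Maslov index of $T\La$ relative to the fibers of $\pi$.

Fix a real analytic structure on $Q$. A small contact isotopy makes
$\La$ real analytic \cite[Chapter 6]{ce}. Since $\alpha$ can be
transported by the same isotopy, in looking for chords we may and will
assume that $\La$ is connected and real analytic.

\subsection{Sheaves and contact isotopies}
We refer to \cite{ks} for microsupports and to \cite{rs} for their
extension to unbounded complexes. Let $\Sh(Q)$ be the category of
sheaves on $Q$ and $\ssi(F)\subset S^*Q$ the image of the microsupport
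of $F$ with the zero section removed. For a closed set $Z\subset
S^*Q$, the sheaves with $\ssi(F)\subset Z$ form the subcategory
$\Sh_Z(Q)$. The objects of $\Loc(Q):=\Sh_\varnothing(Q)$, that is, the
complexes with locally constant cohomology sheaves, are called
\textit{local systems}. No finiteness is required of them. A
\textit{constructible} sheaf is, as usual, bounded and
$\RR$-constructible, so its stalks are finite.

If $F$ is constructible and $\ssi(F)\cap\ssi(E)=\varnothing$, then
\cite[Proposition 5.4.14]{ks} and Verdier duality give
\begin{equation}\label{duality}
\Hom(F,E)\simeq R\Gamma(Q;D'F\otimes E),\qquad
\Hom(F,E)^\vee\simeq\Hom(E,F)[n],
\end{equation}
where $D'F$ is the internal dual of $F$. Microsupports can be detected
by the $\Omega$-lenses of Guillermou and Viterbo.

\begin{lm}[{\cite[Section 3]{gv}}]\label{lens}
For every open set $\Omega\subset S^*Q$ there is a family of sheaves
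$D$, with $\operatorname{supp}D\subset\pi(\Omega)$ and
$\ssi(D)\subset\Omega$, such that a sheaf $F$ satisfies
$\ssi(F)\cap\Omega=\varnothing$ if and only if $\Hom(D,F)=0$ for all
$D$ in the family.
\end{lm}

\begin{te}[\cite{gks}, {\cite[Section 3]{ku}}]\label{isotopy}
Let $\varphi_t$ be a contact isotopy of $S^*Q$ with
$\varphi_0=\mathrm{id}$.
\begin{itemize}
\item[(i)] There are canonical autoequivalences $K_t$ of $\Sh(Q)$,
compatible with composition of isotopies, with $K_0=\mathrm{id}$ and
$\ssi(K_tF)=\varphi_t(\ssi(F))$. The $K_tF$ are the slices of a sheaf
on the product of $Q$ with the time interval, which is locally
constant outside $\bigcup_t\pi(\varphi_t(\ssi(F)))\times\{t\}$.
\item[(ii)] If the contact Hamiltonian is non-positive, there are
continuation maps $K_tF\to K_sF$ for $t\ge s$, natural in $F$ and
compatible with composition.
\item[(iii)] In the situation of {\rm(ii)}, if
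$\ssi(E)\cap\varphi_r(\ssi(F))=\varnothing$ for all $r\in[s,t]$, then
$\Hom(E,K_tF)\to\Hom(E,K_sF)$ is an isomorphism.
\end{itemize}
\end{te}

The autoequivalences associated with the Reeb flow $\psi_t$ will be
denoted by $T_t$.

\subsection{Microlocalization and doubling}
For a closed Legendrian submanifold $\Gamma\subset S^*Q$, let
$\msh(\Gamma)$ be the category of microsheaves on $\Gamma$ and
$m_\Gamma:\Sh_\Gamma(Q)\to\msh(\Gamma)$ the microlocalization functor.
Its kernel is $\Loc(Q)$. The doubling functor $w$ below originates in
\cite{gu} and was developed in \cite{ns}. Statements (i) and (ii), for
an arbitrary Reeb flow, are from \cite{kl}. For (iii) see
\cite{gu,ns}.

\begin{te}\label{doubling}
\begin{itemize}
\item[(i)] For $E,F\in\Sh_\Gamma(Q)$ and small $\delta>0$ one has
$\Hom(E,F)\simeq\Hom(E,T_\delta F)$, and there is an exact triangle
\[
\Hom(E,T_{-\delta}F)\longrightarrow\Hom(E,F)\longrightarrow
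\Hom(m_\Gamma E,m_\Gamma F).
\]
\item[(ii)] For small $\ep>0$ there is a fully faithful functor
$w:\msh(\La)\to\Sh_{\La_{-\ep}\cup\La_\ep}(Q)$ whose
microlocalizations along the two copies of $\La$ are equivalences
$\msh(\La)\to\msh(\La_{\pm\ep})$. Moreover,
\[
\Hom(w(\nu)[-1],G)\simeq\Hom(\nu,m_\La G)
\quad\text{for }\nu\in\msh(\La),\ G\in\Sh_\La(Q).
\]
\item[(iii)] If the Maslov class of $\La$ vanishes, then
$\msh(\La)\simeq\Loc(\La)$. Up to a shift, the stalk of $m_\La G$ at a
point of $\La$ is the microstalk of $G$ at that point.
\end{itemize}
\end{te}

No spin condition appears in (iii) because the coefficient field is
$\kk$.

\subsection{Local systems and loop spaces}\label{loops}
Suppose that $Q$ is simply connected and let $R=C_*(\Omega Q;\kk)$ be
the dg algebra of chains on its based loop space, graded
homologically. Taking the stalk at a point identifies $\Loc(Q)$ with
the category of dg $R$-modules, and compact objects correspond to
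perfect modules. The homology of a perfect module is bounded below and
finite dimensional in each degree.

The trivial module $\kk$ is perfect because $Q$ is a finite complex,
and $\Hom_R(\kk,R)$ is one dimensional by Poincar\'e duality
\cite{dgi}. The same holds for right modules. Every finite module is
an iterated extension of shifts of $\kk$. Hence finite modules are
perfect, and the duality $U\mapsto U^*:=\Hom_R(U,R)$ between perfect
left and right modules preserves finiteness. Also, a $\Hom$ complex or
a derived tensor product of two perfect modules is finite as soon as
one of the two is finite. In particular, replacing a perfect module
$U$ by a truncation $\tau_{\ge j}U$ changes neither its perfectness
nor the finiteness of such a complex.

\section{The sheaf of a chordless Legendrian}

We start from the double of $\La$ and push one of its two components
along the Reeb flow for an infinite time. Although this component may
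accumulate anywhere in $S^*Q$, it leaves no trace in the microsupport
of the limit. This is the content of the first lemma, which is a
sequential form of Kuo's wrapping theorem \cite{ku}.

\begin{lm}\label{limit}
Let $Z\subset S^*Q$ be closed and let $h_t\ge0$, $t\ge0$, be a contact
Hamiltonian with respect to $\alpha$. Assume that every point outside
$Z$ has a neighborhood on which $h_t\equiv1$ for all large $t$. If
$K_t$ is associated with the isotopy $\varphi_t$ generated by $-h_t$,
then for every sheaf $F$
\[
F_\infty:=\holim_{j\to\infty}K_jF\in\Sh_Z(Q).
\]
\end{lm}

\begin{proof}
Let $p\notin Z$ and let $O$ be an open neighborhood of $p$ on which
$h_t\equiv1$ for $t\ge t_0$. The Reeb field is nowhere tangent to the
fibers of $\pi$. So there is $c>0$ such that $\psi_r(p)\in O$ for
$r\in[0,c]$ and $\pi(\psi_c(p))\ne\pi(p)$. Let $B_r$ be the closed
ball centered at $\pi(\psi_r(p))$, of a fixed radius so small that the
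balls are embedded and $B_0\cap B_c=\varnothing$. Choose an open
neighborhood $\Omega$ of $p$ with $\psi_r(\Omega)\subset
O\cap\pi^{-1}(B_r)$ for all $r\in[0,c]$, and let $D$ be one of the
sheaves given by Lemma \ref{lens}.

Fix $s\ge t_0$ and let $L_r$ be associated with the isotopy
$r\mapsto\varphi_{s+r}\varphi_s^{-1}$. The inverse of this isotopy
coincides with $\psi_r$ on $\Omega$. By Theorem \ref{isotopy}(i), the
sheaves $L_r^{-1}D$ are the slices of a sheaf on $Q\times[0,c]$ which
is locally constant outside the tube $\bigcup_rB_r\times\{r\}$. It
vanishes outside the tube at $r=0$, hence for every $r$. Thus
$L_c^{-1}D$ is supported in $B_c$, and so $\Hom(D,L_c^{-1}D)=0$.

The continuation map induces a map
\[
\Hom(L_c^{-1}D,E)\simeq\Hom(D,L_cE)\longrightarrow\Hom(D,E),
\]
natural in $E$. By Yoneda's lemma it is composition with a morphism
$D\to L_c^{-1}D$, so it is zero. Taking $E=K_sF$, we see that
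$\Hom(D,K_{s+c}F)\to\Hom(D,K_sF)$ vanishes for all $s\ge t_0$.
Therefore $\Hom(D,F_\infty)=\holim_j\Hom(D,K_jF)=0$, and Lemma
\ref{lens} gives $p\notin\ssi(F_\infty)$.
\end{proof}

\begin{pr}\label{large}
If $\La$ is chordless and has Maslov class zero, there is a sheaf
$G\in\Sh_\La(Q)$ whose microstalk along $\La$ is finite and non-zero.
\end{pr}

\begin{proof}
Identify $\msh(\La)$ with $\Loc(\La)$. Let $\mu$ be the constant local
system of rank one and $\nu$ the local system corepresenting the stalk
at a point of $\La$, so that $\Hom(\nu,\mu)=\kk$. Apply Theorem
\ref{doubling}(i) to $w(\nu)$ and $w(\mu)$, with
$\Gamma=\La_{-\ep}\cup\La_\ep$. By Theorem \ref{doubling}(ii), the
second term of the triangle has dimension one and the third has
dimension two. Hence $\Hom(w(\nu),T_{-\delta}w(\mu))$ is finite and
non-zero.

For $\delta\le r\le\ep$ the set $\psi_{-r}(\Gamma)$ is disjoint from
$\Gamma$. So, by Theorem \ref{isotopy}(iii), $\Hom(w(\nu),F)$ is also
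finite and non-zero, where
\[
F:=T_{-\ep}w(\mu),\qquad\ssi(F)\subset\La\cup\La_{-2\ep}.
\]
By \eqref{disjoint}, the closed subsets
\[
[0,\infty)\times\La\quad\text{and}\quad
\Big\{(t,x):x\in\La_{-2\ep-t}\ \text{ or }\
\operatorname{dist}(x,\La)\ge\frac1{1+t}\Big\}
\]
of $[0,\infty)\times S^*Q$ are disjoint. Choose a smooth function
$h\ge0$ which equals $0$ near the first and $1$ near the second. The
isotopy generated by $-h_t$ fixes $\La$ and takes $\La_{-2\ep}$ to
$\La_{-2\ep-t}$. Lemma \ref{limit} shows that $G:=\holim_jK_jF$
belongs to $\Sh_\La(Q)$. Using \eqref{disjoint} again, $\ssi(K_tF)$
misses $\Gamma$ for every $t\ge0$. Consequently,
\[
\Hom(\nu,m_\La G)\simeq\Hom(w(\nu),G)[1]
\simeq\holim_j\Hom(w(\nu),K_jF)[1]\simeq\Hom(w(\nu),F)[1].
\]
Up to a shift, the left hand side is the microstalk of $G$.
\end{proof}

The stalks of $G$ need not be finite. When $Q$ is simply connected,
this can be corrected by means of local systems.

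\begin{te}\label{quant}
Let $Q$ be simply connected and let $\La$ be chordless and of Maslov
class zero. Then $\Sh_\La(Q)$ contains a constructible sheaf which is
not a local system.
\end{te}

\begin{proof}
Let $G$ be as in Proposition \ref{large}. Choose a subanalytic Whitney
triangulation of $Q$ such that $\La$ lies in the union of the
conormals of its simplices. Every object of $\Sh_\La(Q)$ is constant
on the open simplices, and for each face $\sigma$ of a simplex
$\sigma'$ there is a generization map $G_\sigma\to G_{\sigma'}$
between the stalks.

We claim that its cone is finite. On $\Sh_\La(Q)$ the stalks and the
microstalk are corepresented by compact objects $P_\sigma$ and $M$,
and the $P_\sigma$ generate (see \cite{na} and
\cite[Section 4]{gps}). Since $\La$ is connected, the right orthogonal
of $M$ is $\Loc(Q)$. The cone $C$ of $P_{\sigma'}\to P_\sigma$ has no
morphisms to local systems, so it lies in the localizing subcategory
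generated by $M$. Being compact, it lies in the thick subcategory
generated by $M$ \cite{ne}. As $\Hom(M,G)$ is finite, so is
$\Hom(C,G)$, which is the claim.

There are finitely many simplices, so the claim has two consequences.
The first is that the cohomology sheaf $\mathcal H^i(G)$ is locally
constant for large $|i|$. The second is that, for every $i$, the map
from $\Gamma(Q;\mathcal H^i(G))$ to any stalk of $\mathcal H^i(G)$ has
finite dimensional kernel and cokernel. To see this, regard $\mathcal
H^i(G)$ as a functor from the poset of simplices to the quotient of
the category of vector spaces by the finite dimensional ones. All its
arrows are isomorphisms and the nerve of the poset is simply
connected, so this functor is isomorphic to a constant one. Global
sections are a finite limit over the poset, and the quotient functor
preserves finite limits.

By the first consequence, truncating $G$ sufficiently far above and
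below changes it only by local systems. We may thus assume that $G$ is
bounded. If it is not constructible, let $m$ be the lowest degree in
which its cohomology sheaf is not constructible, and put
$W=\Gamma(Q;\mathcal H^m(G))$. Writing $W_Q$ for the constant sheaf,
the composition
\[
W_Q[-m]\longrightarrow\mathcal H^m(G)[-m]\longrightarrow
(\tau^{<m}G)[1]
\]
corresponds to a linear map $W\to H^{m+1}(Q;\tau^{<m}G)$. The target
is finite dimensional, so the kernel $W'$ has finite codimension. The
morphism $W'_Q[-m]\to\mathcal H^m(G)[-m]$ lifts to $\tau^{\le m}G$ and
gives a morphism $W'_Q[-m]\to G$. By the second consequence, the cone
of the latter has constructible cohomology in degrees at most $m$. In
higher degrees it has the same cohomology sheaves as $G$, and it has
the same microlocalization along $\La$. After finitely many such steps
we obtain a constructible object of $\Sh_\La(Q)$ with non-zero
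microstalk.
\end{proof}

\section{An obstruction to the absence of chords}

The subcategory $\Loc(Q)\subset\Sh(Q)$ is closed under limits and
colimits, and its inclusion has a left adjoint $\lambda$. In general
$\lambda$ loses much information. The next statement shows that, in
the absence of chords, it preserves the size of the space of
endomorphisms.

\begin{pr}\label{endos}
Let $\La$ be chordless and let $F\in\Sh_\La(Q)$ be constructible. Then
$\lambda F$ is a compact object of $\Loc(Q)$ and
$\End(\lambda F)\simeq\End(F)$ as complexes. In particular,
$\End(\lambda F)$ is finite.
\end{pr}

\begin{proof}
For a local system $L$ we have $\Hom(\lambda F,L)\simeq
R\Gamma(Q;D'F\otimes L)$ by \eqref{duality}. This commutes with direct
sums, so $\lambda F$ is compact.

Put $F_\infty=\holim_jT_{-j}F$. It is a local system, by Lemma
\ref{limit} with $h\equiv1$ and $Z=\varnothing$. Theorem
\ref{isotopy}(iii) gives
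\[
\Hom(L,F_\infty)\simeq\Hom(L,F)\quad\text{and}\quad
\Hom(F,F_\infty)\simeq\Hom(F,T_{-\delta}F)
\]
for every local system $L$ and every $\delta>0$. The second
isomorphism uses \eqref{disjoint}. Combining these with adjunction,
\eqref{duality}, and Theorem \ref{doubling}(i), we obtain
\begin{align*}
\End(\lambda F)^\vee&\simeq\Hom(F,\lambda F)^\vee
\simeq\Hom(\lambda F,F)[n]\simeq\Hom(\lambda F,F_\infty)[n]\\
&\simeq\Hom(F,F_\infty)[n]\simeq\Hom(T_\delta F,F)[n]
\simeq\Hom(F,T_\delta F)^\vee\simeq\End(F)^\vee.
\end{align*}
The last complex is finite because $F$ is constructible and $Q$ is
compact.
\end{proof}

\begin{te}\label{obstruction}
Let $Q$ be closed and simply connected. Suppose that, for some contact
form, $S^*Q$ contains a closed chordless Legendrian submanifold of
Maslov class zero. Then there is a perfect dg module $U$ over
$C_*(\Omega Q;\kk)$ such that $\End(U)$ is finite and $U$ is not
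finite.
\end{te}

\begin{proof}
Take $F$ as in Theorem \ref{quant} and let $U$ be the module
corresponding to $\lambda F$. By Proposition \ref{endos} it is perfect
and $\End(U)$ is finite. If $U$ were finite, the cone $F'$ of
$F\to\lambda F$ would be a constructible object of $\Sh_\La(Q)$ with
$\lambda F'=0$. Proposition \ref{endos} would then give $\End(F')=0$,
that is, $F'=0$. This is impossible since $F$ is not a local system.
\end{proof}

\section{Self-extensions over loop space algebras}

In this section $Q$ is simply connected and $R=C_*(\Omega Q;\kk)$. We
exclude the module of Theorem \ref{obstruction} for the following
bases.

\begin{de}
A closed simply connected manifold $Q$ is of \textit{suspension type}
if $Q\setminus\{\mathrm{pt}\}$ is homotopy equivalent to the
suspension of a connected complex.
\end{de}

\begin{re}\label{range}
Let $Q$ be $(k-1)$-connected, with $k\ge2$ and $n\le3k-1$. By
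Poincar\'e duality, $Q\setminus\{\mathrm{pt}\}$ has the homotopy type
of a $(k-1)$-connected complex of dimension at most $n-k\le2k-1$. Such
a complex is a suspension by Freudenthal's theorem, so $Q$ is of
suspension type. Products of two spheres of dimensions at least two
are also of suspension type, and the class is closed under connected
sums.
\end{re}

\subsection{Modules of bounded growth}
This case is handled by the finiteness of the coefficient field.

\begin{lm}\label{bounded}
Let $U$ be a perfect $R$-module which is not finite. If the numbers
$\dim H_i(U)$ are bounded, then $\End(U)$ is not finite.
\end{lm}

\begin{proof}
Put $U_j=\tau_{\ge j}U$. For a module $V$ bounded below there is a
spectral sequence $H_p(Q)\otimes H_q(V)\Rightarrow
H_{p+q}(\kk\otimes^L_RV)$. Hence the homology of $\kk\otimes^L_RU_j$
vanishes below degree $j$, and its dimension in each degree is bounded
independently of $j$. For large $j$ it also vanishes above degree
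$j+n$. This follows from the triangle $U_j\to U\to\tau_{<j}U$, because
$\kk\otimes^L_RU$ is finite and $\kk\otimes^L_R\tau_{<j}U$ has no
homology above degree $j+n-1$.

Replace $R$ by an Adams--Hilton model \cite{ah}, which is connected
and finite dimensional in each degree. For large $j$, the minimal
semifree model of $U_j[-j]$ has a bounded number of generators, all in
degrees between $0$ and $n$. Over $\kk$ there are only finitely many
such dg modules. So there is an index $j$ with $U_{j'}\simeq
U_j[j'-j]$ for infinitely many $j'>j$. Each of the natural maps
$U_{j'}\to U_j$ is non-zero in homology, since $U$ is not finite. Thus
$\End(U_j)$ has homology in infinitely many degrees. By Subsection
\ref{loops}, $\End(U)$ is not finite either.
\end{proof}

\subsection{The loop space homology}
Let $Q$ be of suspension type and put $b=\dim H_*(Q;\kk)-2$. If
$b\le1$, then $H^*(Q;\kk)$ is $\kk[c]/(c^2)$ or $\kk[c]/(c^3)$, and
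the Eilenberg--Moore spectral sequence shows that the numbers $\dim
H_i(R)$ are bounded.

Assume now that $b\ge2$. By the Bott--Samelson theorem, the loop space
chains of $Q\setminus\{\mathrm{pt}\}$ are quasi-isomorphic to a free
algebra $\kk\langle x_1,\dots,x_b\rangle$ with zero differential. The
$x_i$ are the desuspensions of a basis of the reduced homology, so
their degrees $a_i$ satisfy $1\le a_i\le n-3$. Attaching the top cell
gives \cite{ah}
\[
R\simeq\kk\langle x_1,\dots,x_b,z\rangle,\qquad
dx_i=0,\qquad dz=\omega=\sum_{i=1}^bx_iy_i .
\]
Here $\omega$ is a decomposable polynomial of degree $n-2$ in the
$x_i$, whose quadratic part is dual to the cup product pairing. By
Poincar\'e duality the linear parts of the $y_i$ form a basis of the
span of the $x_i$. So the $y_i$ are again free generators, of degrees
$n-2-a_i$.

Quotients by a relation of this form, with $b\ge2$, are exactly the
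regular algebras of dimension two classified by Zhang \cite{zh}. Thus
$H:=\kk\langle x_1,\dots,x_b\rangle/(\omega)$ has global dimension
two, and the trivial right module has the resolution
\begin{equation}\label{resolution}
0\longrightarrow H\xrightarrow{\ (y_i)\ }H^{\,b}
\xrightarrow{\ (x_i)\ }H\longrightarrow\kk\longrightarrow0,
\end{equation}
where we omit the shifts of degree. It follows that the Poincar\'e
series of $H$ is $1/\Delta(t)$, with
\begin{equation}\label{denominator}
\Delta(t)=1-\sum_{i=1}^bt^{a_i}+t^{n-2}.
\end{equation}
By Anick's criterion \cite{an}, this formula implies that the map
$R\to H$ which sends $z$ to zero is a quasi-isomorphism. Finally,
Piontkovski \cite{pi} proved that these algebras are graded coherent.
Since the opposite algebra has the same form, all of this applies to
both left and right modules.

\subsection{The existence of chords}

\begin{pr}\label{algebra}
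Let $Q$ be of suspension type and let $U$ be a perfect $R$-module. If
$\End(U)$ is finite, then $U$ is finite.
\end{pr}

\begin{proof}
Suppose that $U$ is not finite. If $b\le1$, every perfect module has
bounded Betti numbers and Lemma \ref{bounded} gives a contradiction.
So let $b\ge2$.

By coherence, the homology of a perfect module has a finite resolution
by finitely generated free graded $H$-modules. In particular
$\Tor_2^H(\kk,H_*(U))$ is finite dimensional. By \eqref{resolution},
this space consists of the elements of $H_*(U)$ annihilated by all the
$y_i$. Hence, for large $j$, the module $N:=H_*(\tau_{\ge j}U)$
satisfies $\Tor_2^H(\kk,N)=0$, and it has a resolution
\begin{equation}\label{short}
0\longrightarrow F_1\longrightarrow F_0\longrightarrow
N\longrightarrow0
\end{equation}
by finitely generated free modules. Put $N'=H_*(U^*)$. By Subsection
\ref{loops}, both $N$ and $N'$ are infinite dimensional, while
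$U^*\otimes_R^L\tau_{\ge j}U$ is finite because
$U^*\otimes^L_RU\simeq\End(U)$ is. The K\"unneth spectral sequence
\[
\Tor^H_p(N',N)\Longrightarrow H_*(U^*\otimes^L_R\tau_{\ge j}U)
\]
has only the columns $p=0,1$, so it degenerates. Therefore both
columns are finite dimensional.

Write $P_V(t)$ for the Poincar\'e series of a graded space $V$. Since
$N$ and $N'$ have finite free resolutions, $\Delta P_N$ and $\Delta
P_{N'}$ are Laurent polynomials. Tensoring \eqref{short} with $N'$
shows that
\begin{equation}\label{euler}
\Delta\,P_N\,P_{N'}=P_{\Tor^H_0(N',N)}-P_{\Tor^H_1(N',N)}
\end{equation}
is a Laurent polynomial as well. On the other hand, $P_N$ and $P_{N'}$
have non-negative integer coefficients, infinitely many of which are
non-zero. By Pringsheim's theorem each of them has a pole in $(0,1]$,
and this pole must be a zero of $\Delta$.

Let $b\ge3$. By Descartes' rule of signs, the polynomial
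\eqref{denominator} has at most two positive zeros, counted with
multiplicity. It is positive at $0$ and near $+\infty$, and
$\Delta(1)=2-b<0$. So it has exactly one zero $\rho$ in $(0,1]$, and
$\rho$ is simple. Both $P_N$ and $P_{N'}$ have a pole at $\rho$. Hence
so does the left hand side of \eqref{euler}, a contradiction.

Let $b=2$. Poincar\'e duality gives $a_1+a_2=n-2$, so
$\Delta=(1-t^{a_1})(1-t^{a_2})$. Both series have a pole at $1$, and
\eqref{euler} forces these poles to be simple. All non-zero poles of
$P_N$ are roots of unity, and they are simple too because
$|P_N(s\zeta)|\le P_N(s)$ for $0<s<1$ and $|\zeta|=1$. The
coefficients of $P_N$ are therefore bounded, which contradicts Lemma
\ref{bounded}.
\end{proof}

Theorem \ref{obstruction}, Proposition \ref{algebra}, and Remark
\ref{range} together prove our main result.

\begin{te}\label{main}
Let $Q$ be a manifold of suspension type, for example a closed
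$(k-1)$-connected manifold of dimension at most $3k-1$ with $k\ge2$.
Then, for every contact form defining the standard contact structure
of $S^*Q$, every closed Legendrian submanifold of Maslov class zero
has a Reeb chord. In particular, this holds when $Q$ is any closed
simply connected manifold of dimension four or five.
\end{te}

\begin{re}\label{limits}
The hypothesis on the Maslov class provides an integer grading.
Without it one is led to periodic complexes, for which the truncations
used in Theorem \ref{quant} and Proposition \ref{algebra} are not
available, and we have no proof. The suspension hypothesis enters only
through Proposition \ref{algebra}. Under Koszul duality, that
proposition is a dg form of the Auslander--Reiten conjecture for the
cochain algebra of $Q$. We do not know whether it holds for every
closed simply connected manifold.
\end{re}

\section{Chords in contact quotients}

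Let a compact Lie group $K$ act on a closed manifold $P$. Let
$Z\subset T^*P\setminus0$ be the set of non-zero covectors on which
the momentum map of the lifted action vanishes, and assume that $K$
acts freely on $Z$. Then $\mathcal C_0:=Z/(K\times\RR_+)$ is a closed
contact manifold with symplectization $Z/K$. If $K$ acts freely on
$P$, then $\mathcal C_0$ is $S^*(P/K)$ \cite{dor}. The assumption also
holds for the almost semifree actions of \cite[Section 6]{drr}, for
which $P/K$ may be singular.

\begin{te}\label{quotients}
In this situation, suppose that $P$ is of suspension type and let
$\La\subset\mathcal C_0$ be a closed Legendrian submanifold. Assume
that
\begin{itemize}
\item[(i)] $b_1(\La)=0$, or that
\item[(ii)] $K$ acts freely on $P$ and $\La\subset S^*(P/K)$ has
Maslov class zero.
\end{itemize}
Then $\La$ has a Reeb chord for every contact form on $\mathcal C_0$
defining the reduced contact structure.
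\end{te}

\begin{proof}
The preimage $\widetilde\La\subset Z/\RR_+$ of $\La$ is a closed
$K$-invariant Legendrian submanifold of $S^*P$. Its Maslov class is
represented by the phase map $\widetilde\La\to S^1$, the squared
determinant of $T\widetilde\La$ relative to the fibers. If we compute
it with an invariant metric, this map is $K$-invariant and descends to
$\La$. In case (i) the descended map is null-homotopic. In case (ii)
it represents the Maslov class of $\La$, because $T\La$ and the
vertical distribution of $S^*(P/K)$ are the linear reductions of the
corresponding subspaces upstairs. So $\widetilde\La$ has Maslov class
zero in both cases.

Up to sign, a contact form on $\mathcal C_0$ is a positive function on
$Z/K$, homogeneous of degree one. Pull it back to $Z$, extend it to a
positive homogeneous function on $T^*P\setminus0$, and average over
$K$. The result defines a contact form on $S^*P$ whose Reeb flow
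preserves $Z/\RR_+$ and covers the given Reeb flow. By Theorem
\ref{main}, $\widetilde\La$ has a chord, and its projection is a chord
of $\La$.
\end{proof}

Taking $K$ finite, we see that the conclusion of Theorem \ref{main}
holds for all closed manifolds of dimension four or five with finite
fundamental group.

\section{Example: the K3 surface and complete intersections}

Let $Q$ be the K3 surface. Its intersection form is even of rank $22$,
so in a suitable basis
\[
H_*(\Omega Q;\kk)=\kk\langle x_1,\dots,x_{22}\rangle\Big/
\Big(\sum_{i=1}^{11}(x_{2i-1}x_{2i}+x_{2i}x_{2i-1})\Big).
\]
The Poincar\'e series is $1/(1-22t+t^2)=1+22t+483t^2+\cdots$, and the
zero used in Proposition \ref{algebra} is $\rho=11-2\sqrt{30}$. A
chordless Legendrian of Maslov class zero in the seven-manifold $S^*Q$
would produce two series with a pole at $\rho$ whose product has at
most a simple pole there. In particular, every Legendrian rational
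homology three-sphere in $S^*Q$ has a chord for every contact form.

More generally, let $X\subset\mathbb{C}P^N$ be a smooth complete
intersection of complex dimension $m\ge2$, and let $P\subset S^{2N+1}$
be its preimage under the Hopf map. Then $P$ is the link of an
isolated complete intersection singularity, so it is $(m-1)$-connected
\cite{ha}. Its dimension is $2m+1\le3m-1$, and hence it is of
suspension type. The circle acts freely on $P$ with quotient $X$. By
Theorem \ref{quotients}, every closed Legendrian submanifold of Maslov
class zero in $S^*X$ has a Reeb chord for every contact form.

\end{document}
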